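\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[a4paper,textwidth=155mm,textheight=235mm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ee}{\mathrm e}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\title[Poissonian correlations of all orders]{Poissonian Correlations of All Orders:\\ The Case $\lfloor n\log n\rfloor$ and Other Hardy Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that $(\alpha\lfloor n\log n\rfloor)_{n\ge1}$ has Poissonian correlations of all orders, and exponentially distributed gaps, if and only if $q\log q\,\|q\alpha\|\to\infty$. This covers $\alpha=\sqrt2$ and $\alpha=e$. The criterion extends to all Hardy functions of the critical growth exponent and to tori of every dimension. It shows, for example, that $(\sqrt{n\log n},\sqrt{2n\log n})$ has Poissonian correlations of all orders. We also prove Poissonian pair correlation for $\alpha\lfloor n^c\rfloor$ with $1<c<4/3$ and $\alpha$ any algebraic irrational, solving a problem of Borda, and for $\alpha n\log n$ with $\alpha$ any vector of Roth type in dimension at least three.
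\end{abstract}
\maketitle

\section{Introduction}

Tan, Zhang and Zhou~\cite{TZZ} recently answered a question of Aistleitner, El-Baz and Munsch~\cite{AEM} by showing that $(\alpha n\log n)$ has Poissonian pair correlation for almost every $\alpha$. Such a theorem names no $\alpha$, and the pair correlation does not determine the gaps. The present paper treats individual $\alpha$ and correlations of every order.

Few results of this kind are known. Lutsko and Technau~\cite{LTlog} obtained all correlations for $\alpha(\log n)^A$, $A>1$. Hauke-Treuer~\cite{Hauke} obtained them for $\alpha a_n$, where $\alpha$ is badly approximable and $a_n=o(n\log n)$ runs through a set of rough numbers. For $\alpha n^\theta$ with small $\theta$, finitely many correlations are known~\cite{LST,LTpower,Wang}. Borda~\cite{Borda} showed by a random construction that there are integer sequences $a_n\asymp n^c$, $c>1$, for which $\alpha a_n$ has Poissonian pair correlation for every algebraic irrational $\alpha$. He left open the problem of finding an explicit one. In dimension $d\ge2$ there is a metric theory~\cite{HKLSU,BDM}, but we know of no earlier example given by a closed formula, even for the pair correlation.

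Let $\TT^d=\RR^d/\ZZ^d$. A \emph{box} is a product of bounded intervals. A sequence $(x_n)$ in $\RR^d$ has \emph{Poissonian correlation of order $k\ge2$} if, for all boxes $B_2,\dots,B_k\subset\RR^d$,
\[
 R_N^{(k)}:=\frac1N\#\left\{\begin{array}{l}
 n_1,\dots,n_k\le N\text{ distinct},\\
 x_{n_i}-x_{n_1}\in N^{-1/d}B_i+\ZZ^d\quad(2\le i\le k)
 \end{array}\right\}\longrightarrow\prod_{i=2}^k|B_i|.
\]
The case $k=2$ is \emph{Poissonian pair correlation} (PPC). For $d=1$, the sequence has \emph{exponential gaps} if, for every $s\ge0$, the proportion of gaps of length at most $s/N$ between neighbours among $x_1,\dots,x_N\bmod1$ tends to $1-e^{-s}$.

A \emph{Hardy function of exponent $c$} is a real function $f$ on $[1,\infty)$ whose germ at infinity lies in a Hardy field and which satisfies $f(x)=x^{c+o(1)}$. Examples are $x^c(\log x)^A$ with $A\ge0$. For $\alpha\in\RR^d$ we consider a rounded case and a smooth case:
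\[
\begin{array}{lllll}
 \mathrm{(R)}\quad& d\ge1,\quad& x_n=\alpha\lfloor f(n)\rfloor,\quad&\Delta(j)=\|j\cdot\alpha\|,\quad& c_0=1;\\[2pt]
 \mathrm{(S)}& d\ge2,& x_n=\alpha f(n),&\Delta(j)=|j\cdot\alpha|,& c_0=1-1/d.
\end{array}
\]
Here $j\in\ZZ^d$, and $\|\cdot\|$ is the distance to $\ZZ$. The relevant Diophantine condition is
\begin{equation}\label{D}
 f(|j|^d)\,\Delta(j)\longrightarrow\infty\qquad(|j|\to\infty).
\end{equation}
By Dirichlet's theorem it can hold only if $c\ge c_0$. Our main theorem characterizes the Poissonian sequences at this critical exponent.

\begin{theorem}\label{thm:main}
In either case, let $f$ be a Hardy function of exponent $c_0$. For every $\alpha\in\RR^d$ the following are equivalent:
\begin{enumerate}
\item[(i)] condition \eqref{D} holds;
\item[(ii)] $(x_n)$ has Poissonian correlations of all orders;
\item[(iii)] $(x_n)$ has Poissonian correlation of some order $k\ge2$.
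\end{enumerate}
When $d=1$, they are also equivalent to $(x_n)$ having exponential gaps.
\end{theorem}

Thus all correlations are Poissonian for each of the sequences
\[
 \sqrt2\,\lfloor n\log n\rfloor,\qquad e\lfloor n\log n\rfloor,\qquad
 (2^{1/3},4^{1/3})\lfloor n\log n\rfloor,\qquad
 \bigl(\sqrt{n\log n},\sqrt{2n\log n}\bigr).
\]
For $e$ we use $\|qe\|\gg\log\log q/(q\log q)$; see~\cite{Davis}. The other three follow by taking norms in a number field. By Khintchine's theorem, $\alpha\lfloor n(\log n)^A\rfloor$ has exponential gaps for almost every $\alpha$ if $A>1$, and for almost no $\alpha$ if $0\le A\le1$.

Above the critical exponent we obtain finitely many orders. Say that $\alpha$ has \emph{Roth type} if $\Delta(j)\gg_\kappa|j|^{-c_0d-\kappa}$ for all $j\ne0$ and $\kappa>0$. Almost every $\alpha$ has Roth type. By the theorems of Roth and Schmidt~\cite{Schmidt}, so does every algebraic $\alpha$ with $\Delta(j)\ne0$ for all $j\ne0$.

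\begin{theorem}\label{thm:power}
Let $k\ge2$ and let $f$ be a Hardy function of exponent $c>c_0$. If $c=1$, assume that $f(x)/x\to\infty$.
\begin{enumerate}
\item[(a)] If $c-c_0<1/(k^2+k-3)$ and $\alpha$ has Roth type, then $(x_n)$ has Poissonian correlation of order $k$.
\item[(b)] In case \textup{(R)} with $d=1$ and $c-1<1/(k^2+2k-4)$, the sequence has Poissonian correlation of order $k$ if and only if \eqref{D} holds.
\end{enumerate}
\end{theorem}

In particular, for $1<c<4/3$ the sequence $\alpha\lfloor n^c\rfloor$ has PPC for every algebraic irrational $\alpha$. This solves Borda's problem. Our last theorem is a version of the theorem of~\cite{TZZ} for individual vectors, with no rounding.

\begin{theorem}\label{thm:nlogn}
Let $d\ge3$ and let $\alpha\in\RR^d$ have Roth type in case \textup{(S)}. Then $(\alpha n\log n)$ has PPC. It has Poissonian correlation of order $k$ whenever $d\ge k^2+k-2$.
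\end{theorem}

An example is $(1,\sqrt2,\sqrt3)\,n\log n$. The method does not reach $\alpha n\log n$ for a fixed $\alpha$ in dimension one or two. Nor does it give all orders for a fixed $c>c_0$.

We regard $(x_n)$ as a rotation or a linear flow observed at the times $f(n)$. Up to time $f(N)$, the orbit returns to a box of volume $1/N$ about $K=f(N)/N^{c_0}$ times, and \eqref{D} makes these returns evenly distributed. Starting from $x_n$, a return at time $h$ produces another point of the sequence when $f^{-1}(f(n)+h)$ is within about $1/K$ of an integer. We show that these events are asymptotically independent for different returns. The key estimate is a uniform nondegeneracy bound for linear combinations of translates of $f^{-1}$. It saves a power of $N$ for every $k$, while the losses are powers of $K$. At the critical exponent $K=N^{o(1)}$, so every order is accessible.

Several ingredients have earlier counterparts. Sorting tuples by their differences in a Bohr set is also the first step in~\cite{Hauke}, where a sieve then counts the tuples. The proximity of an implicit root to an integer is used in~\cite{TZZ}, and Wang~\cite{Wang} counts lattice points near level curves to treat $\alpha n^\theta$. A Vandermonde argument for higher correlations appears in~\cite{LTpower}. The obstruction behind \eqref{D} goes back to Rudnick and Sarnak~\cite{RS}; for $d=1$ compare~\cite[Lemma~8]{Borda}.

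Section~\ref{sec:reduction} proves the necessity of \eqref{D}, removes small indices and counts returns. Section~\ref{sec:sums} reduces the theorems to an exponential sum estimate, which is proved in Sections~\ref{sec:derivatives} and~\ref{sec:three}. The appendix collects the facts about Hardy functions.

Write $\ee(t)=\exp(2\pi it)$ and $L=\log N$. Let $g$ be the inverse of $f$ near infinity, and put
\[
 \theta=c-c_0,\qquad M=f(N),\qquad w=N^{c_0-1},\qquad K=\frac M{Nw}=N^{\theta+o(1)}.
\]
Throughout, $N$ is large. Implied constants may depend on $f,\alpha,d,k$, the boxes, the orders of derivatives, and the parameters $\delta,\eps$ introduced below. By Appendix~\ref{app}, for $x\asymp N$, $t\asymp M$ and each $\nu\ge1$,
\begin{equation}\label{sizes}
 f(x)\asymp M,\quad f'(x)\asymp\frac MN,\quad f^{(\nu)}(x)\ll\frac M{N^\nu},\quad
 g'(t)\asymp\frac NM,\quad g^{(\nu)}(t)\ll\frac N{M^\nu}.
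\end{equation}

\section{Reduction of the correlation statistic}\label{sec:reduction}

\subsection{The Diophantine obstruction}

\begin{lemma}\label{lem:obstruction}
Suppose that \eqref{D} fails. Then no correlation of $(x_n)$ is Poissonian. If $d=1$, the gaps are not exponential.
\end{lemma}

\begin{proof}
There are $C>0$ and a sequence of $j$ with $|j|\to\infty$ and $f(|j|^d)\Delta(j)\le C$. We may assume that $j/|j|$ tends to a unit vector $v$. Fix $\lambda>0$ with $4C\lambda^{cd}\le1/10$, and put $N=\lfloor(\lambda|j|)^d\rfloor$. For large $|j|$, \eqref{regular} gives $f(N)\le2\lambda^{cd}f(|j|^d)$. Hence
\[
 \|j\cdot(x_n-x_{n'})\|\le2f(N)\Delta(j)\le\tfrac1{10}\qquad(n,n'\le N).
\]
Choose a box $B$ of positive volume on which $v\cdot y/\lambda\in[1/3,2/3]$. Since $N^{-1/d}j\to v/\lambda$, eventually no difference $x_n-x_{n'}$ lies in $N^{-1/d}B+\ZZ^d$. Taking every $B_i=B$ gives $R_N^{(k)}=0$ for these $N$. When $d=1$, no gap has length between $\lambda/(3N)$ and $2\lambda/(3N)$.
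\end{proof}

\subsection{Small indices}

For $0<\delta<1$, let $R_{N,\delta}^{(k)}$ be the part of $R_N^{(k)}$ in which all indices exceed $\delta N$.

\begin{lemma}\label{lem:small}
Suppose that, for all $2\le k'\le k$, all $\delta$ and all boxes,
\begin{equation}\label{target}
 R_{N,\delta}^{(k')}\longrightarrow(1-\delta)^{k'}\prod_{i=2}^{k'}|B_i|.
\end{equation}
Then $(x_n)$ has Poissonian correlation of order $k$.
\end{lemma}

\begin{proof}
In this proof the constants are independent of $\delta$. Choose a cube $U=[-C,C)^d$ containing $[0,1]^d$ and every $B_i+[0,1]^d$. For a set $A$ of indices and $y\in\TT^d$, put
\[
 X_{A,N}(y)=\#\{(n,\ell)\in A\times\ZZ^d:x_n-y-\ell\in N^{-1/d}U\}.
\]
Let $P$ be a power of two and $A_P=(P/2,P]$, and expand $\int X_{A_P,P}^k$. For large $P$, a tuple of indices contributes at most $|U|/P$, and it contributes only if its differences lie in $P^{-1/d}(U-U)+\ZZ^d$. Sort the tuples by their number of distinct entries and apply \eqref{target} with $\delta=1/2$. This gives $\int X_{A_P,P}^k\ll1$ for all $P$.

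If $P\le N$, the cube $P^{-1/d}U$ contains $\gg N/P$ disjoint translates of $N^{-1/d}U$. Since $t\mapsto t^k$ is superadditive on $[0,\infty)$, we obtain
\[
 \int_{\TT^d}X_{A_P,N}^k\ll P/N.
\]
This also holds for $N<P\le2N$, because $2^d$ translates of $P^{-1/d}U$ then cover $N^{-1/d}U$. Minkowski's inequality yields $\|X_{[1,\delta N],N}\|_{L^k}\ll\delta^{1/k}$ for $0<\delta\le1$.

A tuple counted by $R_N^{(k)}$ is counted by $X_{[1,N],N}(y)^k$ for every $y\in x_{n_1}-N^{-1/d}[0,1]^d$, a set of measure $1/N$. By H\"older's inequality,
\[
 0\le R_N^{(k)}-R_{N,\delta}^{(k)}\le k\int_{\TT^d}X_{[1,\delta N],N}\,X_{[1,N],N}^{k-1}\ll\delta^{1/k}.
\]
Let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Return times}

Assume \eqref{D} from now on. A \emph{return} to a box $B$ is an interval $I$ with a label, defined as follows.
\begin{itemize}
\item In case (R), $I=[h,h+1)$, where $h\in\ZZ$ and $h\alpha\in N^{-1/d}B+\ZZ^d$. The label is $h$.
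\item In case (S), $I=\{t\in\RR:t\alpha-\ell\in N^{-1/d}B\}$, where $\ell\in\ZZ^d$ is such that this set is nonempty. The label is $\ell$.
\end{itemize}
In both cases $h$ denotes the left endpoint of $I$. The returns to $B$ are disjoint and have length $O(w)$. Put $\vartheta(n)=f(n)-\lfloor f(n)\rfloor$ in case (R), and $\vartheta(n)=0$ in case (S). Then
\begin{equation}\label{return}
 x_{n'}-x_n\in N^{-1/d}B+\ZZ^d\quad\Longleftrightarrow\quad
 f(n')-f(n)+\vartheta(n)\text{ lies in a return to }B.
\end{equation}

\begin{lemma}\label{lem:returns}
We have $K\to\infty$. For fixed $C$, there are $O(K)$ returns to $B$ with $|h|\le CM$. Uniformly for intervals $T\subset[-CM,CM]$,
\begin{equation}\label{returnmass}
 \sum_{I:\ h\in T}|I|=\frac{|B|\,|T|}N+o\Bigl(\frac MN\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
If $\Delta(j)=0$ for some $j\ne0$, the multiples of $j$ violate \eqref{D}. Also $f(C'N)\ll M$ for fixed $C'$. Hence \eqref{D} gives
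\begin{equation}\label{dual}
 M\min_{0<|j|\le C'N^{1/d}}\Delta(j)\longrightarrow\infty
\end{equation}
for every fixed $C'$. Dirichlet's theorem provides $j$ with $0<|j|\ll N^{1/d}$ and $\Delta(j)\ll N^{-c_0}$. Thus $K\to\infty$.

Let $(\mathbb G,\mathbb G^\perp)$ be $(\ZZ,\ZZ)$ in case (R) and $(\RR,\{0\})$ in case (S), and give $\mathbb G$ counting or Lebesgue measure. Define a positive measure on $\RR\times\RR^d$ by
\[
 \mu_N(\Psi)=\frac NM\int_{\mathbb G}\sum_{\ell\in\ZZ^d}\Psi\bigl(t/M,\,N^{1/d}(t\alpha-\ell)\bigr)\,dt.
\]
For a Schwartz function $\Psi$, Poisson summation gives
\[
 \mu_N(\Psi)=\sum_{j\in\ZZ^d}\sum_{a\in\mathbb G^\perp}\widehat\Psi\bigl(M(a-j\cdot\alpha),\,N^{-1/d}j\bigr).
\]
Suppose that $\widehat\Psi$ has compact support. By \eqref{dual}, for large $N$ only the term $j=0$, $a=0$ survives. Thus $\mu_N(\Psi)=\int\Psi$, simultaneously for all translates of $\Psi$. Choosing such a $\Psi$ nonnegative and at least one on a unit cube shows that all unit cubes have $\mu_N$-measure $O(1)$. Functions with compactly supported Fourier transform are dense in the Schwartz space, so $\mu_N$ converges vaguely to Lebesgue measure.

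The sum in \eqref{returnmass} is $(M/N)\mu_N(M^{-1}T\times B)+O(w)$, and $w=o(M/N)$. This proves \eqref{returnmass}, the uniformity following from monotonicity in $T$. In case (R) every return has length $w$, so there are $O(M/(Nw))=O(K)$ of them. In case (S), replacing $B$ by $B+[-|\alpha|,|\alpha|]^d$ enlarges every return to one of length at least $w$, and the same bound follows.
\end{proof}

\begin{lemma}\label{lem:separation}
Put $\tau=\theta$ if $\alpha$ has Roth type. Otherwise assume case \textup{(R)} with $d=1$, and put $\tau=2\theta$. Two returns to fixed boxes with different labels satisfy $|h-h'|\ge MN^{-\tau-o(1)}$. A return with nonzero label satisfies $|h|\ge MN^{-\tau-o(1)}$.
\end{lemma}

\begin{proof}
Let $t$ be $h-h'$ or $h$, respectively. Then $|t\alpha-\ell|\ll N^{-1/d}$ for some $\ell\in\ZZ^d$. In case (R), $t$ is a nonzero integer. In case (S), $\ell\ne0$.

We use Khintchine's transference theorem~\cite[Chapter~V]{Cassels}: if $\beta\in\RR^D$ satisfies $\|j\cdot\beta\|\gg_\kappa|j|^{-D-\kappa}$ for all $j\ne0$ and $\kappa>0$, then $\max_i\|q\beta_i\|\gg_\kappa q^{-1/D-\kappa}$ for all $q\ge1$ and $\kappa>0$.

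Suppose that $\alpha$ has Roth type. In case (R), taking $\beta=\alpha$ gives $|t|\ge N^{1-o(1)}$. In case (S), take $\beta=(\alpha_2,\dots,\alpha_d)/\alpha_1$. We have $\ell_1\ne0$, since otherwise $t\ll N^{-1/d}$ and $\ell=0$. Moreover $\|\ell_1\beta_i\|\ll N^{-1/d}$ for every $i$, so $|t|\asymp|\ell_1|\ge N^{(d-1)/d-o(1)}$. In both cases $|t|\ge N^{c_0-o(1)}=MN^{-\theta-o(1)}$.

In the remaining case, \eqref{D} gives $\|t\alpha\|\gg_\kappa|t|^{-c-\kappa}$. Hence $|t|\ge N^{1/c-o(1)}$, and $1/c\ge2-c=c-2\theta$.
\end{proof}

\section{From return times to exponential sums}\label{sec:sums}

We keep the assumptions and the value of $\tau$ from Lemma~\ref{lem:separation}.

\subsection{Localization}

Fix $k$, $\delta$ and $0<\eps<1/10$, and put $Q=\lfloor N^\eps\rfloor$. Split $(\delta N,N]$ into $Q$ intervals $J=(p,p']$ of equal length. Set $h_1=0$. Call real numbers $h_2,\dots,h_k$ \emph{admissible for $J$} if
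\begin{equation}\label{admissible}
 \tfrac12f(\delta N)\le f(x)+h_i\le2M\quad(x\in\bar J),\qquad
 |h_i-h_{i'}|\ge MN^{-\tau-\eps}\quad(1\le i<i'\le k).
\end{equation}
For such shifts and $r=(r_0,r_2,\dots,r_k)$, define
\[
 u_i(x)=g\bigl(f(x)+h_i\bigr),\qquad \phi_r(x)=r_0f(x)+\sum_{i=2}^kr_iu_i(x).
\]
Let $\mathcal R$ be the set of nonzero integer vectors $r$ with $|r_i|\le QK$ for $i\ge2$, and with $|r_0|\le Q^2$ in case (R), $r_0=0$ in case (S). Put
\[
 \mathcal E_N=\sup\sum_{r\in\mathcal R}\Bigl|\sum_{n\in J}\ee\bigl(\phi_r(n)\bigr)\Bigr|,
\]
where the supremum is over all $J$ and all admissible shifts.

\subsection{Counting along returns}

\begin{proposition}\label{prop:reduction}
We have
\[
 R_{N,\delta}^{(k)}=(1-\delta)^k\prod_{i=2}^k|B_i|+o(1)+O(Q\mathcal E_N/N).
\]
\end{proposition}

\begin{proof}
Fix $J=(p,p']$ and returns $I_i$ to $B_i$ whose left endpoints $h_i$ are admissible. Put $\gamma_i=g'(f(p)+h_i)$, so that $\gamma_i|I_i|\ll1/K$. Let $Z$ be the number of tuples $(n,n_2,\dots,n_k)$ with $n\in J$ and $f(n_i)-f(n)+\vartheta(n)\in I_i$ for all $i$. We first show that
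\begin{equation}\label{onetuple}
 Z=|J|\prod_{i=2}^k\gamma_i|I_i|+O\bigl(K^{1-k}(N/Q^2+\mathcal E_N)\bigr).
\end{equation}

In case (R), split the count according to the arc $E=[a/Q,(a+1)/Q)$, $0\le a<Q$, containing $f(n)\bmod1$. In case (S), put $E=\TT$ and $a=0$. The integer $n_i$ must lie in the interval $g(f(n)-\vartheta(n)+I_i)$. By \eqref{sizes}, we have $g'=\gamma_i(1+O(1/Q))$ within distance $O(M/Q)$ of $f(p)+h_i$. The endpoints of this interval are therefore
\[
 u_i(n)-\frac{\gamma_ia}Q+O\Bigl(\frac1{QK}\Bigr),\qquad
 u_i(n)-\frac{\gamma_ia}Q+\gamma_i|I_i|+O\Bigl(\frac1{QK}\Bigr).
\]
Since $K\to\infty$, it contains at most one integer. There are arcs $E_i^-\subset E_i^+$, independent of $n$ and of length $\gamma_i|I_i|+O(1/(QK))$, such that it contains an integer if $u_i(n)\in E_i^-\bmod1$, and only if $u_i(n)\in E_i^+\bmod1$. The arc $E_i^-$ may be empty.

For an arc $A$ and an integer $H\ge1$, Selberg's trigonometric polynomials $S^\pm$ have degree at most $H$ and satisfy
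\[
 S^-\le\mathbf1_A\le S^+,\qquad\int_\TT|S^\pm-\mathbf1_A|\le\frac1{H+1};
\]
see~\cite[Chapter~1]{Montgomery}. Their coefficients have modulus at most $|A|+1/(H+1)$. For several arcs $A_i$, in separate variables, telescoping gives
\[
 \prod_iS_i^+-\sum_i(S_i^+-S_i^-)\prod_{i'\ne i}S_{i'}^+\le\prod_i\mathbf1_{A_i}\le\prod_iS_i^+.
\]
Apply the lower bound to the arcs $E_i^-$ and the upper bound to the arcs $E_i^+$, with $H=\lfloor QK\rfloor$. In case (R), include the arc $E$ with $H=Q^2$. Both resulting polynomials have constant term
\[
 |E|\Bigl(\prod_{i=2}^k\gamma_i|I_i|+O(K^{1-k}/Q)\Bigr),
\]
and their other coefficients are $O(|E|K^{1-k})$. Evaluate them at $(f(n),u_2(n),\dots,u_k(n))$, and sum over $n\in J$ and over $E$. This proves \eqref{onetuple}.

We now sum over the returns, using \eqref{return}. Give $n_1=n$ the label zero. Then two indices coincide exactly when their labels do. Indeed, equal labels give $|f(n_i)-f(n_{i'})|\ll w$, and hence $|n_i-n_{i'}|\ll1/K$. Conversely, $n_i$ determines its label: this is $\lfloor f(n_i)\rfloor-\lfloor f(n)\rfloor$ in case (R), and the lattice point nearest to $(f(n_i)-f(n))\alpha$ in case (S).

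Also $f(n_i)=f(p)+h_i+O(M/Q)$. Thus, for a suitable $C$, the contribution of $n_1\in J$ to $NR_{N,\delta}^{(k)}$ lies between the two sums of $Z$ over returns with distinct nonzero labels and
\begin{equation}\label{ranges}
 f(\delta N)\pm CM/Q<f(p)+h_i\le M\mp CM/Q\qquad(2\le i\le k).
\end{equation}
All these tuples are admissible by Lemma~\ref{lem:separation}, and there are $O(K^{k-1})$ of them by Lemma~\ref{lem:returns}. There are $O(K^{k-2})$ tuples in \eqref{ranges} with a repeated or zero label. Including them changes $\sum\prod_i\gamma_i|I_i|$ by $O(1/K)$.

On either range in \eqref{ranges}, $g'$ has size and total variation $O(N/M)$, and its integral is $(1-\delta)N+O(N/Q)$. Partial summation in \eqref{returnmass} gives, uniformly in $J$,
\[
 \sum_{I_i}\gamma_i|I_i|=(1-\delta)|B_i|+o(1).
\]
The contribution of $J$ is therefore
\[
 |J|\Bigl((1-\delta)^{k-1}\prod_{i=2}^k|B_i|+o(1)\Bigr)+O(N/Q^2+\mathcal E_N).
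\]
Sum over the $Q$ intervals $J$ and divide by $N$.
\end{proof}

\subsection{The required exponential sum estimate}

It now suffices to save a fixed power of $N$ in $\mathcal E_N$. Below, the constants in the exponents $O(\eps)$ depend only on $k$.

\begin{proposition}\label{prop:sums}
\textup{(i)} Let $c\ge1/2$, and assume that $f(x)/x^c\to\infty$ if $c\in\{1/2,1\}$. Put $m=k+1$ if $c>1/2$, and $m=k+2$ if $c=1/2$. Then
\begin{equation}\label{mainbound}
 \mathcal E_N\ll N^{O(\eps)}\Bigl(N^{1/2+(k-1/2)\theta}+N^{1+(k-1)\theta-(1+\theta-(k-1)\tau)/m}\Bigr).
\end{equation}
\textup{(ii)} In case \textup{(S)} with $d=3$, $k=2$ and $f(x)=x\log x$, we have $\mathcal E_N\ll N^{89/90+O(\eps)}$.
\end{proposition}

Part (i) is proved in Section~\ref{sec:derivatives}, and part (ii) in Section~\ref{sec:three}.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
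Assume \eqref{D}. Since $c=c_0$, it implies that $\alpha$ has Roth type, so $\theta=\tau=0$. Lemma~\ref{lem:returns} gives $f(x)/x^c\to\infty$. For every $k$, \eqref{mainbound} yields $\mathcal E_N\ll N^{1-1/(k+2)+O(\eps)}$. Take $\eps$ small in terms of $k$. Proposition~\ref{prop:reduction} then gives \eqref{target} for every order, and Lemma~\ref{lem:small} gives (ii).

Clearly (ii) implies (iii). For $d=1$ it also implies exponential gaps, by the inclusion--exclusion argument in~\cite[Appendix~A]{KR}. Each of these two properties implies (i) by Lemma~\ref{lem:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Here $c>1/2$, so $m=k+1$. Both exponents in the parentheses in \eqref{mainbound} are less than one if
\[
 (2k-1)\theta<1\qquad\text{and}\qquad(k^2-2)\theta+(k-1)\tau<1.
\]
Since $\tau\ge\theta$ and $k^2+k-3\ge2k-1$, the second inequality implies the first. It also implies the corresponding inequalities for all smaller orders.

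In (a), Roth type implies \eqref{D} because $c>c_0$, and $\tau=\theta$. In (b), assuming \eqref{D}, we have $\tau\le2\theta$. In either case the second inequality holds by hypothesis. Proposition~\ref{prop:reduction} and Lemma~\ref{lem:small} give the correlation of order $k$. The converse in (b) is Lemma~\ref{lem:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nlogn}]
We have $\theta=1/d$, so Theorem~\ref{thm:power}(a) applies when $d\ge k^2+k-2$. This includes $k=2$, $d\ge4$. For $k=2$, $d=3$, combine Proposition~\ref{prop:sums}(ii) with Proposition~\ref{prop:reduction} and Lemma~\ref{lem:small}.
\end{proof}

\section{Divided differences and derivative estimates}\label{sec:derivatives}

We prove Proposition~\ref{prop:sums}(i). Put $b=2$ if $c>1/2$, and $b=3$ if $c=1/2$. Then $m=k+b-1$ and $\rho:=1/c-b<0$. Define
\[
 G=M^b|g^{(b)}(M)|,\qquad\psi_N(y)=\frac{g^{(b)}(My)}{g^{(b)}(M)}.
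\]
By Appendix~\ref{app},
\begin{equation}\label{model}
 G=N^{1+o(1)},\qquad\psi_N(y)\longrightarrow y^\rho,
\end{equation}
with locally uniform convergence of each derivative on $(0,\infty)$.

\subsection{Combinations of translates}

\begin{lemma}\label{lem:translates}
Fix $0<a<A$. Let $0<\eta\le1$, let $s_1,\dots,s_k$ be real numbers at mutual distance at least $\eta$, and let $r_1,\dots,r_k\in\RR$. Put $\Psi(y)=\sum_ir_i\psi_N(y+s_i)$. There is a number $\beta\gg\eta^{k-1}\max_i|r_i|$ such that
\[
 \max_{0\le\nu<k}|\Psi^{(\nu)}(y)|\gg\beta,\qquad\max_{0\le\nu\le k}|\Psi^{(\nu)}(y)|\ll\beta
\]
whenever all $y+s_i$ lie in $[a,A]$.
\end{lemma}

\begin{proof}
Write $\psi[y_1,\dots,y_i]$ for a divided difference, allowing repeated nodes. For $\psi(y)=y^\rho$ and $y_1,\dots,y_k\in[a,A]$, consider the matrix
\[
 \bigl(\psi^{(\nu)}[y_1,\dots,y_i]\bigr)_{0\le\nu<k,\ 1\le i\le k}.
\]
A linear relation between its rows gives a function $\sum_\nu a_\nu\psi^{(\nu)}$ vanishing at all $k$ nodes, with multiplicity. This function is $y^{\rho-k+1}$ times a polynomial of degree less than $k$, so it vanishes identically. Since $\rho<0$, the $\psi^{(\nu)}$ are nonzero multiples of distinct powers, and all $a_\nu$ vanish. The matrix is therefore invertible.

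By the Hermite--Genocchi formula, a divided difference is an integral of a derivative over a simplex. The entries are thus continuous in the nodes, and by compactness the matrix and its inverse are uniformly bounded. The same formula and \eqref{model} show that this remains true for $\psi_N$ when $N$ is large.

Newton's interpolation formula gives
\[
 \Psi^{(\nu)}(y)=\sum_{i=1}^k\beta_i\,\psi_N^{(\nu)}[y+s_1,\dots,y+s_i],\qquad
 \beta_i=\sum_{l\ge i}r_l\prod_{i'<i}(s_l-s_{i'}).
\]
The coefficients $\beta_i$ do not depend on $y$ or $\nu$. Both derivative bounds follow with $\beta=\max_i|\beta_i|$. Finally, the inverse relations
\[
 r_l=\sum_{i\ge l}\beta_i\prod_{i'\le i,\ i'\ne l}(s_l-s_{i'})^{-1}
\]
give $|r_l|\ll\eta^{1-k}\beta$.
\end{proof}

\subsection{The size of the phase}

\begin{lemma}\label{lem:phase}
Let the shifts be admissible for $J$ and let $r\in\mathcal R$. Put $R=\max_{i\ge2}|r_i|$. There is $F>0$ such that, throughout $\bar J$,
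\begin{equation}\label{phase}
 \max_{2\le\nu\le m}N^\nu|\phi_r^{(\nu)}|\ge F,\qquad
 \max_{2\le\nu\le m+1}N^\nu|\phi_r^{(\nu)}|\ll F.
\end{equation}
Moreover $F\ll Q^2NK$, and
\[
 F\ge RN^{1-(k-1)(\tau+\eps)-o(1)}\quad\text{if }R\ge1,\qquad
 F\ge KN^{1-o(1)}\quad\text{if }R=0.
\]
\end{lemma}

\begin{proof}
Let $F$ be the minimum over $\bar J$ of the first maximum in \eqref{phase}, attained at $x_0$. By \eqref{sizes} and the chain rule, $F\ll|r_0|M+RN$. Since $r_0=0$ in case (S) and $M=NK$ in case (R), this is $O(Q^2NK)$.

Put $r_1=-\phi_r'(x_0)$ and $t_0=f(x_0)$. On $f(\bar J)$ define
\[
 \Phi(t)=\phi_r(g(t))+r_1g(t)=r_0t+\sum_{i=1}^kr_ig(t+h_i).
\]
The first derivative of $\phi_r(x)+r_1x$ vanishes at $x_0$. The chain rule therefore gives
\begin{equation}\label{atpoint}
 M^\nu|\Phi^{(\nu)}(t_0)|\ll F\qquad(1\le\nu\le m).
\end{equation}
Apply Lemma~\ref{lem:translates} with $s_i=h_i/M$ and $\eta=N^{-\tau-\eps}$, as \eqref{admissible} allows. For $\nu\ge0$,
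\[
 M^{b+\nu}|\Phi^{(b+\nu)}(My)|=G\,|\Psi^{(\nu)}(y)|.
\]
The lower bound in that lemma and \eqref{atpoint} give $G\beta\ll F$. By \eqref{model}, this proves the lower bound for $F$ when $R\ge1$.

The upper bound in that lemma now gives $M^\nu|\Phi^{(\nu)}|\ll F$ throughout $f(\bar J)$, for $b\le\nu\le m+1$. Integrating from $t_0$ and using \eqref{atpoint} extends this to $1\le\nu<b$. Since $\phi_r(x)+r_1x=\Phi(f(x))$, the chain rule proves the second bound in \eqref{phase}.

If $R=0$, we are in case (R), with $b=2$ and $r_0\ne0$. The identity $f''=-(g''\circ f)(f')^3$ gives
\[
 F\ge N^2|f''(x_0)|\asymp GM/N=KN^{1+o(1)}.\qedhere
\]
\end{proof}

\subsection{Completion of the estimate}

We use van der Corput's second derivative test~\cite[Theorem~5.9]{Titchmarsh}: if $|\phi''|\asymp\lambda$ on an interval of length at most $N$, then the sum of $\ee(\phi(n))$ over it is $O(N\lambda^{1/2}+\lambda^{-1/2})$.

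\begin{lemma}\label{lem:vdc}
The bounds \eqref{phase} imply $\sum_{n\in J}\ee(\phi_r(n))\ll F^{1/2}+NF^{-1/m}$.
\end{lemma}

\begin{proof}
We may assume that $F\ge1$. By \eqref{phase}, $J$ splits into $O(1)$ intervals, on each of which $|\phi_r^{(\nu)}|\ge F/(2N^\nu)$ for one $\nu\in[2,m]$. If $\nu=2$, apply the second derivative test directly.

If $\nu\ge3$, Rolle's theorem shows that $\phi_r''$ has $O(1)$ intervals of monotonicity. Put $\lambda_0=F^{2/\nu}N^{-2}$. An interval on which $|\phi_r''|\le\lambda_0$ has length
\[
 \ll(\lambda_0N^\nu/F)^{1/(\nu-2)}=NF^{-1/\nu},
\]
by the mean value theorem for an equally spaced difference of $\phi_r''$ of order $\nu-2$. Hence the set where $|\phi_r''|\le\lambda_0$ contributes $O(1+NF^{-1/\nu})$. Divide the rest into the sets $\lambda<|\phi_r''|\le2\lambda$, with $\lambda=2^i\lambda_0\ll FN^{-2}$ and $i\ge0$. Each consists of $O(1)$ intervals. The second derivative test and two geometric series bound their total contribution by $O(F^{1/2}+\lambda_0^{-1/2})$. Finally, $\lambda_0^{-1/2}=NF^{-1/\nu}\le NF^{-1/m}$.
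\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sums}\textup{(i)}]
There are $O(Q^2R^{k-2})$ vectors in $\mathcal R$ with a given $R\ge1$. By Lemmas~\ref{lem:phase} and~\ref{lem:vdc}, the vectors with $R\ge1$ contribute
\begin{align*}
 &\ll N^{O(\eps)}\sum_{1\le R\le QK}R^{k-2}\Bigl((NK)^{1/2}+N\bigl(RN^{1-(k-1)\tau}\bigr)^{-1/m}\Bigr)\\
 &\ll N^{O(\eps)}\Bigl(N^{1/2}K^{k-1/2}+NK^{k-1}\bigl(KN^{1-(k-1)\tau}\bigr)^{-1/m}\Bigr).
\end{align*}
The $O(Q^2)$ vectors with $R=0$ contribute $\ll N^{O(\eps)}((NK)^{1/2}+N(NK)^{-1/m})$, which is no larger. Substituting $K=N^{\theta+o(1)}$ gives \eqref{mainbound}.
\end{proof}

\section{The \texorpdfstring{$B$}{B}-process and the fifth derivative estimate}\label{sec:three}

We prove Proposition~\ref{prop:sums}(ii). Here $M=NL$, $K=N^{1/3}L$ and $\theta=\tau=1/3$, so \eqref{mainbound} just fails to give a saving. Write $h=h_2$ and $u=u_2$. Then
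\[
 u\log u-x\log x=h,\qquad x\asymp u\asymp N,\qquad MN^{-1/3-\eps}\le|h|\le2M.
\]

\subsection{The root as a function of the slope}

Put
\[
 z=\log(u/x),\qquad\Lambda=1+\log u,\qquad v=1-u'(x)=z/\Lambda,\qquad\omega(z)=\frac1{e^z-1}.
\]
We have $|z|\asymp|h|/M\ll1$. Also
\[
 \frac{dz}{dx}=\frac{x(1+\log x)-u(1+\log u)}{xu\Lambda}\ne0,
\]
so $z$ may be used as a parameter. With $W=\Lambda-1+z\omega(z)\asymp L$, the root equation becomes
\begin{equation}\label{root}
 x=\frac{h\,\omega(z)}W,\qquad\Lambda-1+\log W=\log|h|+z+\log|\omega(z)|.
\end{equation}

Let $\mathcal D=z\,d/dz$. The function $z\omega(z)$ extends to a smooth positive function on $\RR$. Hence $\mathcal D^\nu(z\omega)$ and $\mathcal D^\nu\log|\omega|$ are $O(1)$ for each $\nu\ge1$. The second identity in \eqref{root} gives
\[
 (1+W^{-1})\,\mathcal D\Lambda=z+\mathcal D\log|\omega|-W^{-1}\mathcal D(z\omega).
\]
By induction, $\mathcal D^\nu\Lambda\ll1$ for $\nu\ge1$. Thus $\mathcal D^\nu\log W$ and $\mathcal D^\nu\log\Lambda$ are $O(1/L)$. In particular $v$ is also a parameter, and $v\,d/dv=(1-\mathcal D\log\Lambda)^{-1}\mathcal D$. The first identity in \eqref{root} yields
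\[
 \Bigl(v\frac d{dv}\Bigr)^\nu\log x=\mathcal D^\nu\log|\omega|+O(1/L)\qquad(\nu\ge1).
\]
The quantity $v^\nu x^{-1}d^\nu x/dv^\nu$ is a universal polynomial in these logarithmic derivatives. Therefore
\[
 \frac{v^\nu}x\,\frac{d^\nu x}{dv^\nu}=\frac{z^\nu\omega^{(\nu)}(z)}{\omega(z)}+O(1/L).
\]
For $z>0$ we have $\omega(z)=\sum_{n\ge1}e^{-nz}$, and $\omega(-z)=-1-\omega(z)$. Thus no derivative of $\omega$ vanishes at any $z\ne0$. The main term above tends to $(-1)^\nu\nu!$ as $z\to0$. Consequently
\begin{equation}\label{dualderivatives}
 \Bigl|\frac{d^\nu x}{dv^\nu}\Bigr|\asymp\frac N{|v|^\nu}\qquad(1\le\nu\le4).
\end{equation}

\subsection{The transformed sum}

Let $1\le|r|\le QK$ and $\phi(x)=r(u(x)-x)$, so that $\ee(\phi(n))=\ee(ru(n))$ and $\phi'=-rv$. Put $V=|rh|/(ML)$. Then $|rv|\asymp V$ and
\begin{equation}\label{V}
 |r|N^{-1/3-2\eps}\ll V\ll N^{1/3+\eps}.
\end{equation}
By \eqref{dualderivatives} and the rules for differentiating an inverse function,
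\[
 |\phi''|\asymp V/N,\qquad\phi'''\ll V/N^2,\qquad\phi^{(4)}\ll V/N^3.
\]
Under these bounds, the van der Corput $B$-process~\cite[Lemma~3.6]{GK} gives
\[
 \sum_{n\in J}\ee(\phi(n))=\ee(\pm1/8)\sum_{\mu\in\phi'(\bar J)\cap\ZZ}\frac{\ee(\phi^*(\mu))}{|\phi''(x_\mu)|^{1/2}}+O\bigl((N/V)^{1/2}+L\bigr),
\]
where $\phi'(x_\mu)=\mu$ and $\phi^*(\mu)=\phi(x_\mu)-\mu x_\mu$.

The dual interval has length $O(V)$, and $(\phi^*)'(\mu)=-x_\mu$. By \eqref{dualderivatives}, the weight is monotone and of size $(N/V)^{1/2}$, and $|(\phi^*)^{(5)}|\asymp\lambda:=N/V^4$. The fifth derivative test~\cite[Theorem~5.13]{Titchmarsh} bounds the sum of $\ee(\phi^*(\mu))$ over any subinterval by
\[
 O\bigl(1+V\lambda^{1/30}+V^{7/8}\lambda^{-1/30}\bigr).
\]
Partial summation and \eqref{V} now give
\begin{align*}
 \sum_{n\in J}\ee(ru(n))&\ll N^{8/15}V^{11/30}+N^{7/15}V^{61/120}+(N/V)^{1/2}+L\\
 &\ll N^{O(\eps)}\bigl(N^{59/90}+N^{2/3}|r|^{-1/2}\bigr).
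\end{align*}
Summing over $r$ yields $\mathcal E_N\ll N^{O(\eps)}(N^{89/90}+N^{5/6})$. This proves Proposition~\ref{prop:sums}(ii).\qed

\appendix
\section{Hardy functions}\label{app}

A Hardy field is a field of germs of real functions at $+\infty$ which is closed under differentiation; see~\cite{Rosenlicht}. Each element has a limit in $[-\infty,\infty]$, and we may enlarge the field to contain $\RR(x)$. If $f\to\infty$ lies in such a field $\mathcal H$, then $f$ is eventually increasing. Its inverse $g$ lies in the Hardy field $\{U\circ g:U\in\mathcal H\}$, and has exponent $1/c$.

Let $U$ lie in a Hardy field, with $|U(x)|=x^{\gamma+o(1)}$. The function $xU'/U$ has a limit, which equals $\gamma$ by l'H\^opital's rule. If an element $Y$ has a finite limit, then $xY'\to0$, since any other limit would make $Y$ unbounded. The functions $Y_\nu=x^\nu U^{(\nu)}/U$ satisfy $Y_{\nu+1}=xY_\nu'+(Y_1-\nu)Y_\nu$. Induction on $\nu$, and integration of $U'/U$, give
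\begin{equation}\label{regular}
 \frac{x^\nu U^{(\nu)}(x)}{U(x)}\longrightarrow\gamma(\gamma-1)\cdots(\gamma-\nu+1),\qquad
 \frac{U(xy)}{U(x)}\longrightarrow y^\gamma,
\end{equation}
the latter locally uniformly in $y>0$. Applied to $f$ and $g$, this proves \eqref{sizes}.

To prove \eqref{model}, it suffices to show that $|g^{(b)}(t)|=t^{\rho+o(1)}$ and apply \eqref{regular} to $U=g^{(b)}$. If $c\notin\{1/2,1\}$, then $b=2$ and $t^2g''/g$ has a finite nonzero limit, as required.

If $c\in\{1/2,1\}$, then $b-1=1/c$ and $\rho=-1$. By \eqref{regular} and the assumption $f(x)/x^c\to\infty$,
\[
 Y:=g^{(b-1)}\sim(b-1)!\,g(t)/t^{b-1}\longrightarrow0,\qquad Y=t^{o(1)}.
\]
The function $\log|Y'|/\log t$ has a limit $\gamma$, because $tY''/Y'$ has one. Since $Y'=o(Y/t)$, we have $\gamma\le-1$. If $\gamma<-1$, then $Y(t)=-\int_t^\infty Y'$ would be $O(t^{-\kappa})$ for some $\kappa>0$, a contradiction. Thus $\gamma=-1=\rho$.

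\begin{thebibliography}{99}
\bibitem{AEM} C. Aistleitner, D. El-Baz and M. Munsch, \emph{A pair correlation problem, and counting lattice points with the zeta function}, Geom. Funct. Anal. 31 (2021), 483--512.
\bibitem{BDM} T. Bera, M. K. Das and A. Mukhopadhyay, \emph{Poissonian pair correlation for higher dimensional real sequences}, arXiv:2310.09541.
\bibitem{Borda} B. Borda, \emph{Poissonian pair correlations of random subsequences of $\{n\alpha\}$}, arXiv:2612.05438.
\bibitem{Cassels} J. W. S. Cassels, \emph{An Introduction to Diophantine Approximation}, Cambridge University Press, 1957.
\bibitem{Davis} C. S. Davis, \emph{Rational approximations to $e$}, J. Austral. Math. Soc. Ser. A 25 (1978), 497--502.
\bibitem{GK} S. W. Graham and G. Kolesnik, \emph{Van der Corput's Method of Exponential Sums}, Cambridge University Press, 1991.
\bibitem{Hauke} M. Hauke-Treuer, \emph{The bad and rough rotation is Poissonian}, arXiv:2506.01736.
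\bibitem{HKLSU} A. Hinrichs, L. Kaltenb\"ock, G. Larcher, W. Stockinger and M. Ullrich, \emph{On a multi-dimensional Poissonian pair correlation concept and uniform distribution}, arXiv:1809.05672.
\bibitem{KR} P. Kurlberg and Z. Rudnick, \emph{The distribution of spacings between quadratic residues}, Duke Math. J. 100 (1999), 211--242.
\bibitem{LST} C. Lutsko, A. Sourmelidis and N. Technau, \emph{Pair correlation of the fractional parts of $\alpha n^\theta$}, arXiv:2106.09800.
\bibitem{LTpower} C. Lutsko and N. Technau, \emph{Correlations of the fractional parts of $\alpha n^\theta$}, arXiv:2112.11524.
\bibitem{LTlog} C. Lutsko and N. Technau, \emph{Full Poissonian local statistics of slowly growing sequences}, Compos. Math. 161 (2025).
\bibitem{Montgomery} H. L. Montgomery, \emph{Ten Lectures on the Interface Between Analytic Number Theory and Harmonic Analysis}, American Mathematical Society, 1994.
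\bibitem{Rosenlicht} M. Rosenlicht, \emph{Hardy fields}, J. Math. Anal. Appl. 93 (1983), 297--311.
\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The pair correlation function of fractional parts of polynomials}, Comm. Math. Phys. 194 (1998), 61--70.
\bibitem{Schmidt} W. M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970), 189--201.
\bibitem{TZZ} B. Tan, Z. Zhang and Q.-L. Zhou, \emph{Metric Poissonian pair correlation property. Part 2: The case $n\log n$}, arXiv:2610.22833.
\bibitem{Titchmarsh} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.
\bibitem{Wang} H. Wang, \emph{Poissonian correlations for $\alpha n^\theta$ and lattice points. I. Pair correlation}, arXiv:2612.25338.
\end{thebibliography}
\end{document}
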